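\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\ls}{\hat K_{\mathrm{ls}}}
\newcommand{\ur}{\overline r}
\newcommand{\lr}{\underline r}

\title{Sharp minimax risk for convex set estimation from support functions, and the inefficiency of least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact asymptotics of the minimax risk for estimating a compact convex set in $\R^d$ from noisy values of its support function in random directions. Near every set, smooth or not, the risk is governed by an explicit curvature integral, and one estimator attains it near all sets at once. The least squares estimator is asymptotically minimax in no dimension. It loses a constant factor when $d\le4$, a factor of order at least $\sqrt{\log n}$ when $d=5$, and a power of $n$ when $d\ge6$.
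\end{abstract}

\section{Introduction}

A nonempty compact convex set $K\subset\R^d$, $d\ge2$, is determined by its support function $h_K(u):=\max_{x\in K}x\cdot u$. This paper is about recovering $K$ from the data
\begin{equation}\label{model}
Y_i=h_K(u_i)+\xi_i,\qquad i=1,\dots,n.
\end{equation}
The directions $u_i$ are independent draws from a probability measure $\nu$ on the sphere $S^{d-1}$, which has a density $p$ with respect to surface measure $\omega$. The errors $\xi_i$ are independent $N(0,\sigma^2)$ variables, independent of the directions, and $\sigma$ is known. The loss and the minimax risk are
\[
\ell_r^2(K,L):=\int(h_K-h_L)^2\,d\nu,\qquad
R_r(n):=\inf_{\hat K}\sup_{K\in\K^d(\Gamma)}\E_K\ell_r^2(K,\hat K),
\]
where $\K^d(\Gamma)$ consists of the compact convex subsets of the ball of radius $\Gamma$ about the origin.

The model arose in tomography \cite{PW} and laser radar \cite{LKW}. It is also a basic example of multivariate estimation under a shape constraint. The usual procedure is the least squares estimator $\ls$, by which we mean any measurable choice of a minimizer of $\sum_i(Y_i-h_L(u_i))^2$ over all compact convex sets $L$. Two questions have guided the theory: how well can $K$ be estimated, and does least squares do that well?

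We first recall what is known. For well-spread fixed designs, Gardner, Kiderlen and Milanfar \cite{GKM} bounded the squared error of $\ls$ by a multiple of
\begin{equation}\label{gkm}
n^{-4/(d+3)}\quad(d\le4),\qquad n^{-1/2}(\log n)^2\quad(d=5),\qquad n^{-2/(d-1)}\quad(d\ge6).
\end{equation}
Guntuboyina \cite{G} proved that $R_r(n)=O(n^{-4/(d+3)})$ for every design, and that this order is exact for the uniform design. Least squares has therefore been regarded as optimal when $d\le4$. For $d\ge6$, Kur, Rakhlin and Guntuboyina \cite{KRG} showed that the last rate in \eqref{gkm} is attained up to logarithmic factors; see \cite{KGGS} for the analogue in convex regression. These papers leave the case $d=5$ undecided. Kur and Putterman \cite{KP} constructed polynomial-time estimators for convex regression that have the optimal rate up to logarithms. The dependence of the risk on the unknown object has been studied for univariate convex functions \cite{GS} and planar sets \cite{CGW}.

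All these risk bounds hold up to constant or logarithmic factors, so they cannot distinguish between two estimators with the same rate. For Sobolev ellipsoids, Pinsker \cite{P} obtained a theory of efficiency by showing that a linear estimator is asymptotically minimax. We know of no such theory for integrated squared error under a convexity constraint. We develop one here and use it to answer both questions.

Let $F_K(u)$ be the product of the principal radii of curvature of $K$ in the direction $u$. It is defined for almost every $u$, for every $K$. Put
\begin{equation}\label{A}
A_\nu(K):=\int_{S^{d-1}}F_K^{2/(d+3)}\,p^{(d-1)/(d+3)}\,d\omega .
\end{equation}
We prove that there is a constant $\kappa_d\in(0,\infty)$, depending only on $d$, for which the following statements hold.

\begin{enumerate}
\item \emph{Local efficiency} (Theorems \ref{upper} and \ref{lower}). On every neighborhood of every $K$, the maximal risk of every estimator is at least
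\[
\bigl(\kappa_dA_\nu(K)-o(1)\bigr)\,(\sigma^2/n)^{4/(d+3)}.
\]
There is an estimator, depending on neither $\nu$ nor $\Gamma$, whose risk is asymptotically at most this quantity along every sequence $K_n\to K$. Thus $A_\nu(K)$ plays the part that inverse Fisher information plays in parametric problems.

\item \emph{The minimax risk} (Theorem \ref{global}). The sequence $n^{4/(d+3)}R_r(n)$ converges for every design density. For the uniform design, with $\omega_d:=\omega(S^{d-1})$,
\begin{equation}\label{unif}
R_r(n)\sim\kappa_d\,\omega_d^{4/(d+3)}\,\sigma^{8/(d+3)}\,\Gamma^{2(d-1)/(d+3)}\,n^{-4/(d+3)}.
\end{equation}

\item \emph{Least squares is never asymptotically minimax} (Theorems \ref{low} and \ref{high}). Take the uniform design. For $d=2,3,4$, the maximal risk of $\ls$ exceeds $R_r(n)$ by a factor bounded away from one, and such a loss occurs near every $K$ with $A_\nu(K)>0$. For $d=5$, the maximal risk is at least $c\sqrt{\log n/n}$, so even the rate is suboptimal. For $d\ge6$, it is at least $cn^{-2/(d-1)}$, which removes the logarithmic factors from \cite{KRG}.
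\end{enumerate}

The inefficiency for $d\le4$ covers the dimensions in which the model is used. Its proof does not compute either risk constant. It shows that the optimality conditions for least squares keep $\ls$ at a distance from every Bayes rule whose risk is of the minimax order.

The results have three limitations. The constant $\kappa_d$ is given by the variational formula \eqref{kappa}, and we have no closed form for it. The efficient estimator is not computationally practical. For $d=5$, we do not determine the exact power of the logarithm in the risk of $\ls$.

Several ideas come from earlier work. Rescaling a white noise problem and maximizing Bayes risks are familiar from \cite{DL,DJ}. Reducing a convex body locally to a paraboloid is standard in polytopal approximation \cite{Gr}. We compare experiments using the entropic Kneser--Poulsen theorem of Aishwarya and Li \cite{AL} and the relation between information and mean squared error \cite{GSV}. For $d\ge5$, the unfavorable set is a polytope close to the ball, as in \cite{KRG}. The factor $\sqrt{\log n}$ comes from a multiscale construction in the spirit of \cite{AKT}.

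Section \ref{not} fixes notation. Section \ref{wn} solves the problem in white noise, and Section \ref{rd} transfers the solution to \eqref{model}. Least squares is treated in Section \ref{lsq}. Three appendices contain auxiliary lemmas.

\section{Notation}\label{not}

Throughout,
\[
k:=d-1,\qquad \beta:=\frac4{k+4},\qquad q(x):=\frac{|x|^2}2\quad(x\in\R^k).
\]
The closed unit balls of $\R^k$ and $\R^d$ are $B$ and $B_d$, and $|U|$ is the volume of $U\subset\R^k$. We write $\nu_n$ for the empirical measure of the directions and $\ell_f^2(K,L):=\int(h_K-h_L)^2d\nu_n$. The Hausdorff distance is $\ell_H(K,L):=\max_{S^{d-1}}|h_K-h_L|$, and $\B(K,\eta)$ is the closed Hausdorff ball of radius $\eta$ about $K$. We identify sets with their support functions. With this identification, $\B(K,\eta)$ and $\K^d(\Gamma)$ are compact and convex.

\emph{Charts.} For $u\in S^{d-1}$, identify $u^\perp$ with $\R^k$. The \emph{chart function} of $K$ at $u$ is $f_K(x):=h_K(u+x)$. It is convex, and it is $\Gamma$-Lipschitz if $K\in\K^d(\Gamma)$. Put $\langle x\rangle:=(1+|x|^2)^{1/2}$ and $\psi_u(x):=(u+x)/\langle x\rangle$. Then $h_K\circ\psi_u=f_K/\langle x\rangle$, and $\psi_u$ has Jacobian $\langle x\rangle^{-d}$.

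Convexity is a local property. Consequently, if we alter chart functions on finitely many compact sets with disjoint images in the sphere, and each alteration preserves convexity, the result is again a support function.

By Aleksandrov's theorem, for almost every $u$ the chart function at $u$ has a second-order Taylor expansion at $0$. We denote its Hessian by $H_K(u)$, so that $F_K=\det H_K$. The function $F_K$ is the density of the absolutely continuous part of the surface area measure of $K$ \cite{S}. In particular,
\begin{equation}\label{area}
\int F_K\,d\omega\le\omega_d\Gamma^k\qquad\text{for }K\in\K^d(\Gamma).
\end{equation}
The integrand in \eqref{A} is $F_K^{\beta/2}p^{1-\beta}$, so $A_\nu(K)$ is finite by H\"older's inequality.

\emph{Covering numbers.} Let $M(\F,\epsilon)$ be the covering number of a class of functions in the supremum norm. Bronshtein \cite{B} proved that
\begin{equation}\label{bron}
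\log M(\F,\epsilon)\le C_0\,\epsilon^{-k/2}\qquad\text{for all }\epsilon>0,
\end{equation}
when $\F=\K^d(\Gamma)$, with $C_0=C(d)\Gamma^{k/2}$. The same bound holds for uniformly bounded, uniformly Lipschitz convex functions on a ball or cube in $\R^k$, with $C_0$ depending only on the domain and the two bounds.

\emph{Gaussian experiments.} A \emph{prior} always has finite support. Suppose that $\theta$ is drawn from a prior on a Hilbert space and that we observe $\theta+t^{-1/2}Z$, where $Z$ is standard Gaussian on the span of the support. Let $m(t)$ be the mean squared error of the posterior mean, and let $I(t)$ be the mutual information between $\theta$ and the observation. Then \cite{GSV}
\begin{equation}\label{immse}
m\text{ is nonincreasing},\qquad I(t)=\frac12\int_0^tm(s)\,ds .
\end{equation}
For a class $\F\subset L^2(\mu)$, let $r(\F,\mu,t)$ be the supremum of $m(t)$ over priors on $\F$. Let $\ur(\F,\mu)$ and $\lr(\F,\mu)$ be the upper and lower limits of $t^\beta r(\F,\mu,t)$ as $t\to\infty$. We use three elementary properties.

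\begin{enumerate}
\item[(P1)] The function $r$ depends only on the distances within $\F$. Multiplying squared distances by $\alpha$ changes $r(t)$ into $\alpha r(\alpha t)$, and so multiplies $\ur$ and $\lr$ by $\alpha^{1-\beta}$.

\item[(P2)] For mutually singular $\mu_j$, we have $r(\F,\sum_j\mu_j,t)\le\sum_jr(\F,\mu_j,t)$. Equality holds if the restrictions of a member of $\F$ to the different pieces can be chosen independently, as product priors show.

\item[(P3)] Under \eqref{bron}, if $\mu$ has total mass at most $\tau$, then $I(t)\le(C_0+1)(t\tau)^{1-\beta}$ for every prior, and $t^\beta r(\F,\mu,t)\le2(C_0+1)\tau^{1-\beta}$.
\end{enumerate}
For (P3), comparison with the uniform mixture over an $\epsilon$-net gives $I(t)\le C_0\epsilon^{-k/2}+t\tau\epsilon^2/2$, as in \cite{YB}. Take $\epsilon=(t\tau)^{-\beta/2}$ and use $m(t)\le2I(t)/t$.

The letters $c$ and $C$ denote positive constants that may vary from line to line. Unless stated otherwise, they depend only on $d$.

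\section{White noise setting}\label{wn}

In this section we compute $\ur$ and $\lr$ for small Hausdorff balls. We start with a model problem on the paraboloid.

\subsection{The constant $\kappa_d$}

For a closed cube or ball $U\subset\R^k$, let $\D(U)$ be the class of convex functions on $\R^k$ that equal $q$ outside $U$. These functions are uniformly bounded and uniformly Lipschitz on bounded sets. Write $r_U(t):=r(\D(U),dx,t)$ and define
\begin{equation}\label{kappa}
\kappa_d:=\sup_{t>0}\,t^\beta r_{[0,1]^k}(t).
\end{equation}

\begin{theorem}\label{cell}
We have $0<\kappa_d<\infty$. For every cube or ball $U$, $\lim_{t\to\infty}t^\beta r_U(t)=\kappa_d|U|$.
\end{theorem}

\begin{proof}
The constant is finite by (P3), and positive because $\D([0,1]^k)$ has more than one element. Put $\phi(t):=t^\beta r_{[0,1]^k}(t)$. The rescaling $f\mapsto a^2f(\cdot/a)$ fixes $q$ and multiplies squared distances by $a^{k+4}$. Translations change $q$ only by an affine function. So (P1) gives, for every cube $Q$ of side $a$,
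\begin{equation}\label{scale}
t^\beta r_Q(t)=|Q|\,\phi(a^{k+4}t)\le\kappa_d|Q|.
\end{equation}
Perturbations of $q$ on disjoint compact sets can be made independently. Hence $r_U\ge\sum_jr_{U_j}$ for disjoint cubes or balls $U_j\subset U$.

Fix $t_0$ and take $a=(t_0/t)^{1/(k+4)}$. As $t\to\infty$, disjoint cubes of side $a$ fill all but $o(1)$ of the volume of $U$. Therefore $\liminf t^\beta r_U(t)\ge|U|\phi(t_0)$, and we may take the supremum over $t_0$.

For the upper bound, enclose $U$ in a cube $Q$ and fill $Q\setminus U$ in the same way. By \eqref{scale}, $\limsup t^\beta r_U(t)+\kappa_d|Q\setminus U|\le\kappa_d|Q|$.
\end{proof}

We now describe the cells on which a set $K$ resembles the model. Write $g:=F_K^{\beta/2}p^{1-\beta}$. Call $u$ \emph{regular} if $H:=H_K(u)$ exists and is positive definite, $p(u)>0$, and $u$ is a Lebesgue point of $p$ and $g$. For such a $u$ and for $a>0$, define the cell $E:=\psi_u(aH^{-1/2}B)$ and the normalized functions
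\[
\tilde f_L(y):=a^{-2}(f_L-T)(aH^{-1/2}y),
\]
where $T$ is the first-order Taylor polynomial of $f_K$ at $0$. A change of variables gives
\begin{equation}\label{change}
\int_E(h_L-h_{L'})^2d\nu=\alpha\int_B(\tilde f_L-\tilde f_{L'})^2\chi\,dy,\qquad\alpha:=a^{k+4}F_K(u)^{-1/2}p(u).
\end{equation}
Here $\chi(y)=p(\psi_u(x))\langle x\rangle^{-d-2}/p(u)$ with $x=aH^{-1/2}y$. Note that $\alpha^{1-\beta}|B|=g(u)\,|aH^{-1/2}B|$. It follows that, for any $\zeta>0$, all sufficiently small cells at $u$ satisfy
\begin{equation}\label{good}
\sup_{2B}|\tilde f_K-q|\le\zeta^2,\qquad\int_B|\chi-1|\le\zeta,\qquad
\Bigl|\alpha^{1-\beta}|B|-\int_Eg\,d\omega\Bigr|\le\zeta\int_Eg\,d\omega .
\end{equation}
We call such cells \emph{$\zeta$-good}. The cells at a given point have bounded eccentricity. By Vitali's covering theorem \cite[Chapter IV]{Saks}, almost all regular points can be covered by countably many disjoint $\zeta$-good cells, with $a$ as small as we wish.

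In the next two proofs, $o_\zeta(1)$ denotes a quantity that depends only on $\zeta$ and $d$ and tends to zero with $\zeta$.

\subsection{Upper bound}

\begin{theorem}\label{wnupper}
For every $K$, $\lim_{\eta\to0}\ur(\B(K,\eta),\nu)\le\kappa_dA_\nu(K)$.
\end{theorem}

\begin{proof}
The map $L\mapsto L+\tau B_d$ preserves distances and replaces $H_K$ by $H_K+\tau I$. By dominated convergence, $A_\nu(K+\tau B_d)\to A_\nu(K)$ as $\tau\to0$. We may therefore assume that $H_K$ is positive definite almost everywhere. Then $\nu$-almost every point is regular.

Fix a small $\zeta$, and choose finitely many disjoint $\zeta$-good cells whose union has $\nu$-measure at least $1-\zeta$. Choose $\eta\le1$ so small that, in each of these cells, $|\tilde f_L-q|\le2\zeta^2$ on $2B$ for all $L\in\B(K,\eta)$.

Consider one cell $E$, and let $\F$ be the class of the restrictions of these functions $\tilde f_L$ to $B$. It satisfies \eqref{bron} with $C_0=C(d)$. For $f\in\F$, define
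\[
\Phi f:=\max\{f+\zeta/2-3\zeta^2,\ (1+\zeta)q\}\ \text{ on }B,\qquad\Phi f:=(1+\zeta)q\ \text{ outside }B.
\]
Near $\partial B$ the second entry of the maximum is the larger one, so $\Phi f\in(1+\zeta)\D(B)$. Where $|y|^2\le1-10\zeta$, the maximum equals the first entry. Also, $|\Phi f-\Phi f'|\le|f-f'|$ on $B$. Hence
\[
\Bigl|\int_B(f-f')^2\chi-\int_B(\Phi f-\Phi f')^2\Bigr|\le\int_B(f-f')^2\bigl(|\chi-1|+1_{\{|y|^2>1-10\zeta\}}\bigr).
\]
The weight on the right has integral at most $C\zeta$. Lemma \ref{stable} (in Appendix \ref{appA}), with $\delta=\zeta^{(1-\beta)/2}$, and Theorem \ref{cell} give $\ur(\F,\chi\,dy)\le\kappa_d|B|+o_\zeta(1)$. By \eqref{change}, \eqref{good} and (P1),
\[
\ur(\B(K,\eta),\nu|_E)\le(\kappa_d+o_\zeta(1))\int_Eg\,d\omega .
\]
By (P3), the part of the sphere outside the cells contributes at most $C(K)\zeta^{1-\beta}$. We add the contributions using (P2) and let $\zeta\to0$.
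\end{proof}

\subsection{Lower bound}

\begin{theorem}\label{wnlower}
For every $K$ and every $\eta>0$, $\lr(\B(K,\eta),\nu)\ge\kappa_dA_\nu(K)$.
\end{theorem}

\begin{proof}
Almost every point of $\{g>0\}$ is regular. So there are finitely many disjoint $\zeta$-good cells $E$ with $\sum_E\int_Eg\,d\omega\ge A_\nu(K)-\zeta$. In each cell, put
\[
f_0:=\max\{\tilde f_K,\ (1-\zeta)q+\zeta/2-2\zeta^2\}\ \text{ on }B,\qquad f_0:=\tilde f_K\ \text{ outside }B.
\]
By \eqref{good}, $f_0=\tilde f_K$ near $\partial B$, so $f_0$ is convex. It equals the second entry of the maximum where $|y|^2\le1-6\zeta$. Let $B':=\sqrt{1-7\zeta}\,B$. Then
\[
f_0+(1-\zeta)(f-q),\qquad f\in\D(B'),
\]
are convex functions that agree with $\tilde f_K$ outside $B$.

These alterations can be made independently in the different cells. They move $h_K$ by at most $Ca^2$, so they produce members of $\B(K,\eta)$ if the cells are small enough. Lemma \ref{stable}, with $\Phi$ the identity, and Theorem \ref{cell} give $\lr(\D(B'),\chi\,dy)\ge\kappa_d|B|-o_\zeta(1)$. By (P1), (P2), \eqref{change} and \eqref{good},
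\[
\lr(\B(K,\eta),\nu)\ge(\kappa_d-o_\zeta(1))\sum_E\int_Eg\,d\omega .
\]
Now let $\zeta\to0$.
\end{proof}

\section{Random design setting}\label{rd}

We return to \eqref{model}. Given the directions, it is the Gaussian experiment in $L^2(\nu_n)$ with $t=n/\sigma^2$. For a prior on convex sets, let $m_{\nu_n}$ and $m_\nu$ denote the function $m$ of Section \ref{not} in $L^2(\nu_n)$ and $L^2(\nu)$, respectively.

Fix $K$ and $0<\delta\le1/4$. By Lemma \ref{design} (in Appendix \ref{appB}), if $\eta$ is small and $n$ is large, then with probability at least $1-\exp(-n^{1-\beta})$,
\begin{equation}\label{iso}
|\ell_f^2-\ell_r^2|\le\delta^2\bigl(\min(\ell_f^2,\ell_r^2)+n^{-\beta}\bigr)
\end{equation}
for all pairs of sets in $\B(K,\eta)$. On this event, Lemma \ref{compare} shows that, for every prior on $\B(K,\eta)$ and every $t$,
\begin{equation}\label{transfer}
m_{\nu_n}(t)\le(1+2\delta)\,m_\nu((1-2\delta)t)+\delta n^{-\beta}.
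\end{equation}
The same inequality holds with $\nu$ and $\nu_n$ interchanged.

\subsection{Upper bound: an efficient estimator}

Let $\B_1,\B_2,\dots$ enumerate the Hausdorff balls that have rational radius and are centered at polytopes with rational vertices. Set aside the last $\lceil n/\log n\rceil$ observations, and let $n_1$ be the number that remain. For every $j\le n$ with $\B_j\subset\K^d(\log n)$, use the first $n_1$ observations to form an estimator $\hat K_j\in\B_j$ such that
\begin{equation}\label{condmm}
\sup_{L\in\B_j}\E_L\bigl[\ell_f^2(L,\hat K_j)\mid u_1,\dots,u_{n_1}\bigr]\le r(\B_j,\nu_{n_1},n_1/\sigma^2)+1/n .
\end{equation}
Here $\ell_f$ refers to the first $n_1$ directions.

Such an estimator exists. For a normal mean in a compact subset of $\R^{n_1}$, there is a least favorable distribution, and its posterior mean is minimax with maximal risk equal to its Bayes risk \cite{W}. The risk of a posterior mean is jointly continuous in the parameter and the prior distribution. We can therefore take the posterior mean for the first prior, in a fixed countable dense list of priors on $\B_j$, that satisfies \eqref{condmm}. This choice is measurable in the directions.

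Finally, let $\hat K_{\mathrm{eff}}$ be the candidate $\hat K_j$ with the smallest residual sum of squares on the observations that were set aside.

\begin{theorem}\label{upper}
For every design density $p$, every compact convex set $K$ and every sequence $K_n\to K$ in the Hausdorff metric,
\[
\limsup_{n\to\infty}\,(n/\sigma^2)^{4/(d+3)}\,\E_{K_n}\ell_r^2(K_n,\hat K_{\mathrm{eff}})\le\kappa_dA_\nu(K).
\]
\end{theorem}

\begin{proof}
Fix $\delta$, and take $\eta$ small enough for \eqref{iso}. Choose $j$ so that $K$ is interior to $\B_j$ and $\B_j\subset\B(K,\eta)$. For large $n$, we have $K_n\in\B_j$, and $\hat K_j$ is one of the candidates.

Apply \eqref{iso} and \eqref{transfer} with $n_1$ in place of $n$, together with \eqref{condmm}. When \eqref{iso} fails, the loss is at most $4\eta^2$. Since $n_1/n\to1$, we obtain
\[
\limsup_{n\to\infty}\,(n/\sigma^2)^\beta\,\E_{K_n}\ell_r^2(K_n,\hat K_j)\le(1+C\delta)\,\ur(\B(K,\eta),\nu)+C\delta\sigma^{-2\beta}.
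\]
Lemma \ref{select}, applied conditionally on the first $n_1$ observations, gives
\[
(1-\delta)\,\E_{K_n}\ell_r^2(K_n,\hat K_{\mathrm{eff}})\le\E_{K_n}\ell_r^2(K_n,\hat K_j)+O\bigl((\log n)^4/n\bigr).
\]
The last term is $o(n^{-\beta})$. Let $\eta\to0$, using Theorem \ref{wnupper}, and then let $\delta\to0$.
\end{proof}

\subsection{Lower bound}

For a class $\mathcal C$ of convex sets, let $b_n(\mathcal C)$ be the supremum, over priors on $\mathcal C$, of the Bayes risk in \eqref{model} under the loss $\ell_r^2$. Every estimator has maximal risk at least $b_n(\mathcal C)$ on $\mathcal C$.

\begin{theorem}\label{lower}
For every design density $p$, every compact convex set $K$ and every $\eta>0$,
\[
\liminf_{n\to\infty}\,(n/\sigma^2)^{4/(d+3)}\,b_n(\B(K,\eta))\ge\kappa_dA_\nu(K).
\]
\end{theorem}

\begin{proof}
Fix $\delta$. We may decrease $\eta$ so that \eqref{iso} applies. Take a prior on $\B(K,\eta)$, and let $L$ and $L'$ be conditionally independent draws from the posterior. Given the directions, the Bayes risks for the losses $\ell_r^2$ and $\ell_f^2$ are the expectations of $\ell_r^2(L,L')/2$ and $\ell_f^2(L,L')/2$. The second of these equals $m_{\nu_n}(t)$, with $t=n/\sigma^2$.

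On the event \eqref{iso}, we may use \eqref{transfer} with the two measures interchanged. The first Bayes risk is then at least
\[
\frac{m_{\nu_n}(t)-\delta^2n^{-\beta}}{1+\delta^2}\ge\frac{m_\nu(t/(1-2\delta))}{(1+\delta^2)(1+2\delta)}-2\delta n^{-\beta}.
\]
This event does not depend on the prior, and its probability tends to one. Take the supremum over priors, apply Theorem \ref{wnlower}, and let $\delta\to0$.
\end{proof}

\subsection{The limit of $R_r(n)$}

\begin{theorem}\label{global}
For every design density $p$,
\[
\lim_{n\to\infty}(n/\sigma^2)^{4/(d+3)}R_r(n)=\kappa_d\max_{K\in\K^d(\Gamma)}A_\nu(K).
\]
The same holds with $R_r(n)$ replaced by $b_n(\K^d(\Gamma))$, or by the maximal risk of $\hat K_{\mathrm{eff}}$ on $\K^d(\Gamma)$. For the uniform design, the maximum is attained at $\Gamma B_d$, and \eqref{unif} holds.
\end{theorem}

\begin{proof}
If $K\in\K^d(\Gamma)$ and $0<\tau<1$, then $\B((1-\tau)K,\tau\Gamma)\subset\K^d(\Gamma)$. Moreover, $A_\nu((1-\tau)K)=(1-\tau)^{k\beta/2}A_\nu(K)$. So Theorem \ref{lower} gives
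\[
\liminf_{n\to\infty}\,(n/\sigma^2)^\beta\,b_n(\K^d(\Gamma))\ge\kappa_d\sup_{\K^d(\Gamma)}A_\nu .
\]
For the upper bound, choose $K_n\in\K^d(\Gamma)$ at which the risk of $\hat K_{\mathrm{eff}}$ is within $1/n$ of its supremum. Pass to a subsequence along which the normalized risk tends to its upper limit and $K_n$ converges to some $K^*$. By Theorem \ref{upper}, that upper limit is at most $\kappa_dA_\nu(K^*)$. This proves all three limits, and shows that $K^*$ maximizes $A_\nu$.

If $p=1/\omega_d$, Jensen's inequality and \eqref{area} give
\[
A_\nu(K)=\omega_d^\beta\int F_K^{\beta/2}\,\frac{d\omega}{\omega_d}\le\omega_d^\beta\,\Gamma^{k\beta/2},
\]
with equality for $K=\Gamma B_d$.
\end{proof}

\begin{remark}
Only the absolutely continuous part of the surface area measure enters \eqref{A}. In particular $A_\nu$ vanishes at polytopes, and $\hat K_{\mathrm{eff}}$ has risk $o(n^{-4/(d+3)})$ along every sequence of sets that converges to a polytope.
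\end{remark}

\section{Least squares}\label{lsq}

In this section $\nu$ is uniform. Constants may depend on $d$, $\sigma$ and $\Gamma$, and on any auxiliary parameter once it has been fixed. They never depend on $n$. Put
\[
R_{\mathrm{ls}}(n):=\sup_{K\in\K^d(\Gamma)}\E_K\ell_r^2(K,\ls).
\]

\subsection{Lower bound for $d\le4$}

\begin{theorem}\label{low}
Let $d\in\{2,3,4\}$. Then $\liminf_{n\to\infty}R_{\mathrm{ls}}(n)/R_r(n)>1$. Moreover, for every $K$ with $A_\nu(K)>0$,
\[
\inf_{\eta>0}\ \liminf_{n\to\infty}\,(n/\sigma^2)^{4/(d+3)}\sup_{L\in\B(K,\eta)}\E_L\ell_r^2(L,\ls)>\kappa_dA_\nu(K).
\]
\end{theorem}

Suppose that $K$ is drawn from a prior on $\K^d(\Gamma)$. Let $\bar K\in\K^d(\Gamma)$ be the Bayes rule, whose support function is the posterior mean of $h_K$. Then
\[
\E\ell_r^2(K,\ls)=\E\ell_r^2(K,\bar K)+\E\ell_r^2(\bar K,\ls).
\]
Theorem \ref{low} therefore follows from Theorems \ref{lower} and \ref{global} and the next result. For the local statement, take $\Gamma$ so large that $\K^d(\Gamma)$ contains the Hausdorff ball of radius one about the given set.

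\begin{theorem}\label{notbayes}
Let $d\in\{2,3,4\}$. For every $b>0$ there is $b'>0$ such that, for all large $n$ and every prior on $\K^d(\Gamma)$,
\[
\E\ell_r^2(K,\bar K)\ge b\,n^{-\beta}\quad\Longrightarrow\quad\E\ell_r^2(\bar K,\ls)\ge b'n^{-\beta}.
\]
\end{theorem}

\begin{proof}
Put $\epsilon:=n^{-\beta/2}$ and $V:=n\epsilon^2=\epsilon^{-k/2}$. If the theorem fails, then along some sequence $n\to\infty$ there are priors with
\begin{equation}\label{contra}
\E\ell_r^2(K,\bar K)\ge b\epsilon^2,\qquad\E\ell_r^2(\bar K,\ls)=o(\epsilon^2).
\end{equation}
By Theorem \ref{global}, it follows that $\E\ell_r^2(K,\ls)\le C\epsilon^2$.

Write $h$, $\bar h$ and $\hat h$ for the support functions of $K$, $\bar K$ and $\ls$. We derive contradictory bounds for
\[
G:=\sum_i\bigl(Y_i-\hat h(u_i)\bigr)\bigl(\hat h(u_i)-h(u_i)\bigr).
\]
Use the $2d$ charts at the points $\pm e_j$. The images of $[-1,1]^k$ under these charts tile the sphere. Cut each copy of $[-1,1]^k$ into $m^k$ cubes of side $\Delta=2/m$, where $m=\lceil1/(S\sqrt\epsilon)\rceil$ and the constant $S$ is chosen in Step 1. Write $f$ and $\hat f$ for the chart functions of $K$ and $\ls$.

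\emph{Step 1: $f$ is curved in a positive fraction of the cubes.}
On a cube $Q$, let $f^*$ be the supremum of the affine functions that lie below $f$ on $\partial Q$. Then $f^*\ge f$. If the boundary values of $f$ change by at most $s$, then so does $f^*$. Given $\theta\in(0,1)$, call $Q$ \emph{deep} if $\sup_Q(f^*-f)>\theta\epsilon$. Let $\bar p$ be the expected fraction of deep cubes.

Let $\Theta>1$. By \eqref{bron}, we can partition $\K^d(\Gamma)$ into at most $\exp(C\Theta^{-k/2}V)$ classes, within each of which the chart functions differ by at most $\Theta\epsilon$ on $[-1,1]^k$. We refine this partition so that they differ by at most $\theta\epsilon$ on the boundaries of all the cubes.

These boundaries lie in $Cm$ hyperplanes through the origin of $\R^d$. On each hyperplane, $h_K$ is the support function of a member of $\K^{d-1}(\Gamma)$. Each hyperplane therefore multiplies the number of classes by at most $\exp(C_{\theta,\Theta}\,\epsilon^{-(k-1)/2})$. For $k\ge2$ this is \eqref{bron} in dimension $d-1$. For $k=1$ there are only two values to specify, and each is already known to within $\Theta\epsilon$. The logarithm of the number of classes is thus at most $(C\Theta^{-k/2}+C_{\theta,\Theta}/S)V$.

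Pick one set in each class, with chart functions $f_0$, and put $f_1:=\min(f_0^*,f_0+\Theta\epsilon)$. For every set in the class,
\[
-\theta\epsilon\le f_1-f\le2\Theta\epsilon\ \text{ everywhere},\qquad|f_1-f|\le2\theta\epsilon\ \text{ on the cubes that are not deep}.
\]
Transfer the functions $f_1$ to the sphere and select one of them by least squares. The Bayes rule does at least as well as this procedure, so Lemma \ref{select} gives
\[
b\le C\bigl(\theta^2+\Theta^{-k/2}+C_{\theta,\Theta}/S\bigr)+C\Theta^2\bar p .
\]
Fix $\theta$ small, $\Theta$ large and then $S$ large, so that the first term is at most $b/2$. Then $\bar p\ge p_0$ for some constant $p_0>0$. The total number of cubes is now of order $V$.

\emph{Step 2: $f$ and $\hat f$ are controlled in most cubes.}
For a cube with center $z$, consider
\[
\sum_{j=1}^k\bigl(f(z+2k\Delta e_j)+f(z-2k\Delta e_j)-2f(z)\bigr).
\]
Each term is nonnegative and telescopes along a row of cubes. Since $f$ is $\Gamma$-Lipschitz, the average of the sum over all cubes is at most $C\Delta^2\le C\epsilon$. We can thus fix $\Lambda$ so that the sum is at most $\Lambda\epsilon$ for all but a fraction $p_0/2$ of the cubes. Call these cubes \emph{moderate}.

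Let $Q$ be moderate and let $T$ be an affine support of $f$ at $z$. Then $0\le f-T\le\Lambda\epsilon$ at the points $z\pm2k\Delta e_j$. The same bounds hold on their convex hull, which contains the concentric cube $4Q$. In particular, $f-T$ is $C\epsilon/\Delta$-Lipschitz on $Q$. For $x\in Q$, apply Jensen's inequality to $\hat f-T$ on the translate of $Q$ centered at $x$. This gives
\[
\hat f(x)-f(x)\le\hat f(x)-T(x)\le\Lambda\epsilon+\frac1{|Q|}\int_{2Q}|\hat f-f| .
\]
The average of the last term over all cubes is at most $C\ell_r(K,\ls)$, which has expectation at most $C\epsilon$. By Markov's inequality we can fix $\Lambda'$ so that the cubes which are moderate but violate
\begin{equation}\label{tame}
\hat f-f\le\Lambda'\epsilon\quad\text{on }Q
\end{equation}
form an expected fraction at most $p_0/16$ of all cubes.

\emph{Step 3: narrow perturbations.}
Let $Q$ be deep and moderate. The expected fraction of such cubes is at least $p_0/2$. Rescale $Q$ to a unit cube and divide function values by $\epsilon$. There are a point $x_0$ and an affine function $T_0$ with $T_0\le f$ on $\partial Q$ and $T_0(x_0)>f(x_0)+\theta$. The function
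\[
f(x)-T_0(x)-\frac\theta{2k}|x-x_0|^2
\]
is at least $-\theta/2$ on $\partial Q$ and is less than $-\theta$ at $x_0$. Let $x_1$ minimize it over $Q$. Subtracting the minimum value and completing the square, we find an affine function $T_1$ with $T_1(x_1)=f(x_1)$ and
\[
f-T_1\ge\frac\theta{2k}|x-x_1|^2\ \text{ on }Q,\qquad f-T_1\ge\theta/2\ \text{ on }\partial Q.
\]
For $0<s<\theta/2$, put $v:=(T_1+s-f)_+$. Then $f+v$ is convex. The support of $v$ lies in the interior of $Q$ and has diameter at most $C\sqrt s$. The function $v$ is $C$-Lipschitz and has maximum $s$. Consequently,
\[
\|v\|_2\ge c(s)>0,\qquad\|v\|_1\le Cs^{k/4}\|v\|_2,
\]
where $C$ does not depend on $s$.

Let $v_Q$ be the corresponding perturbation of $h$ on the sphere, and put $\sigma_Q^2:=\sigma^2n\int v_Q^2\,d\nu$. Since $n\epsilon^2\Delta^k$ is of order one,
\[
\sigma_Q\ge c(s),\qquad n\epsilon\int v_Q\,d\nu\le Cs^{k/4}\sigma_Q,\qquad0\le v_Q\le s\epsilon .
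\]
Condition on $K$. Fix $s$ so small that, by Markov's inequality, $\Lambda'\epsilon\sum_iv_Q(u_i)\le\sigma_Q/10$ with probability at least $0.9$. By the Berry--Esseen theorem, $\sum_i\xi_iv_Q(u_i)\ge\sigma_Q/5$ with probability at least $0.4$ for large $n$, uniformly in $K$ and $Q$. Hence there is $c_1>0$ such that
\begin{equation}\label{active}
\sum_i(\xi_i-\Lambda'\epsilon)\,v_Q(u_i)\ge c_1
\end{equation}
with conditional probability at least $1/4$.

\emph{Step 4: a lower bound for $G$.}
Call a cube \emph{active} if it is deep and moderate and satisfies \eqref{tame} and \eqref{active}. The expected fraction of active cubes is at least $p_0/8-p_0/16=p_0/16$.

The function $h':=h+\sum_{Q\text{ active}}v_Q$ is a support function. Least squares is a projection onto a convex set, so $\sum_i(Y_i-\hat h(u_i))(h'-\hat h)(u_i)\le0$. This says that
\[
G\ge\sum_{Q\text{ active}}\sum_i\bigl(\xi_i-(\hat h-h)(u_i)\bigr)v_Q(u_i)\ge c_1\,\#\{\text{active cubes}\}.
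\]
Thus there is $c_2>0$ such that, for any events $\Omega$ with $\P(\Omega)\to1$,
\begin{equation}\label{Glow}
\E[G1_\Omega]\ge c_2V\qquad\text{for large }n.
\end{equation}

\emph{Step 5: an upper bound for $G$.}
Fix a small $\delta$. Let $\Omega$ be the event that $\ell_r(\bar K,\ls)\le\delta\epsilon$ and that the conclusion of Lemma \ref{design} holds for $\K^d(2\Gamma)$. It depends only on the data, and $\P(\Omega)\to1$ by \eqref{contra}.

The Lipschitz constant of a support function is at most $C$ times its $L^2(\nu)$ norm. So on $\Omega$ we have $\ell_H(\bar K,\ls)\to0$ uniformly. For large $n$, it follows that $\ls\in\K^d(2\Gamma)$ and $\ell_f(\bar K,\ls)\le2\delta\epsilon$ on $\Omega$.

The difference $h-\bar h$ has conditional mean zero given the data. Using this twice, we get
\begin{align*}
\E[G1_\Omega]&=\E\Bigl[1_\Omega\sum_i\bigl(Y_i-\hat h(u_i)\bigr)(\hat h-\bar h)(u_i)\Bigr]\\
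&=\E\Bigl[1_\Omega\sum_i\xi_i(\hat h-\bar h)(u_i)\Bigr]-n\,\E\bigl[1_\Omega\,\ell_f^2(\bar K,\ls)\bigr].
\end{align*}
Drop the last term. Bound the first by the supremum over all pairs in $\K^d(2\Gamma)$ at $\ell_f$-distance at most $2\delta\epsilon$. Dudley's entropy bound, applied conditionally on the directions, and \eqref{bron} give
\[
\E[G1_\Omega]\le C\sqrt n\int_0^{2\delta\epsilon}x^{-k/4}\,dx\le C\delta^{1-k/4}V,
\]
because $k\le3$. For small $\delta$ this contradicts \eqref{Glow}.
\end{proof}

\subsection{Lower bound for $d\ge5$}

\begin{theorem}\label{high}
Let $\gamma_n:=\sqrt{\log n/n}$ if $d=5$, and $\gamma_n:=n^{-2/(d-1)}$ if $d\ge6$. There is $c>0$ such that $R_{\mathrm{ls}}(n)\ge c\gamma_n$ for all large $n$. In particular, $R_{\mathrm{ls}}(n)/R_r(n)\to\infty$.
\end{theorem}

The proof compares two Gaussian complexities. We bound both in terms of a single function $w$, which is why no logarithm is lost. Let $\Lc$ be the class of convex, $1$-Lipschitz functions on $[0,1]^k$ that are bounded by $1$ in absolute value. For a measure $\mu$ of mass at most one on the cube, let $X_1,\dots,X_n$ be independent with law $\mu$ and independent of the errors. The missing mass is placed at an extra point where all functions vanish. Put
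\[
W(\mu):=\E\sup_{f\in\Lc}\sum_{i=1}^n\xi_if(X_i),\qquad w(s):=W(s\,dx)\quad(0<s\le1).
\]
For fixed points $x_i$, the quantity $\E\sup_f\sum_i\xi_ib_if(x_i)$ is convex and even in each $b_i$, and hence nondecreasing in $|b_i|$. Therefore $W$ is nondecreasing in $\mu$, and weights in $[1/2,1]$ change it by at most a factor of two. Splitting the sum shows that $W$ is subadditive in $\mu$, so $w(Cs)\le\lceil C\rceil w(s)$.

Lemma \ref{width} (in Appendix \ref{appC}) shows that, for $k\ge4$, $0<\eta\le1$ and $N:=ns\ge2$,
\begin{equation}\label{wfacts}
w(\eta s)\le C\sqrt\eta\,w(s),\qquad w(s)\ge cN^{1-2/k},\qquad w(s)\ge c\sqrt{N\log N}\ \text{ if }k=4 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{high}]
By scaling, assume that $\Gamma=1$. Define $\rho$ by $\rho^4=c_0\gamma_n$, where the small constant $c_0$ is chosen in Step 1. Let $z_1,\dots,z_M$ be a maximal $\rho$-separated subset of the sphere, and let $P$ be its convex hull. Then $M$ is of order $\rho^{-k}$, and $1-\rho^2/2\le h_P\le1$. We take $P$ as the true set.

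Put $N:=n\rho^k$ and $T:=\rho^{2-k}w(\rho^k)$. For large $n$ we have $N\ge n^{1/3}$, and \eqref{wfacts} gives
\begin{equation}\label{Tlow}
T\ge c\,n\gamma_n=c\,n\rho^4/c_0,\qquad w(\rho^k)\ge c\sqrt N,
\end{equation}
where $c$ does not depend on $c_0$. Write $X(L):=\sum_i\xi_i(h_L-h_P)(u_i)$.

\emph{Step 1: $X(\ls)$ is large.}
Let $R:=k+2$, and choose at least $c\rho^{-k}$ disjoint caps of the form $\psi_u(R\rho B)$. Extend each $f\in\Lc$ to a convex $1$-Lipschitz function on $\R^k$. In each cap, replace the chart function $\langle x\rangle$ of the unit ball by
\[
\max\bigl\{\langle x\rangle,\ 1+\rho^2\bigl(f(x/\rho)+k\bigr)\bigr\},\qquad|x|\le R\rho .
\]
For small $\rho$, the maximum equals its first entry near $|x|=R\rho$ and its second entry on $[0,\rho]^k$. We obtain a convex set $L$ with $\ell_H(L,P)\le C_1\rho^2$.

In each cap, choose $f$ to maximize the contribution to $X(L)$ of the observations in $\psi_u([0,\rho]^k)$. This contribution has expectation at least $c\rho^2w(\rho^k)$. All other terms of $X(L)$ have mean zero. Hence
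\[
Z:=\sup\{X(L):\ell_H(L,P)\le C_1\rho^2\}
\]
satisfies $\E Z\ge c_1T$. By the Efron--Stein inequality, $\operatorname{Var}Z\le Cn\rho^4=o(T^2)$.

The definition of least squares gives $X(\ls)\ge X(L)-n\ell_f^2(L,P)/2$ for every $L$. Thus $X(\ls)\ge Z-C_1^2n\rho^4/2$. By \eqref{Tlow}, we can fix $c_0$ so small that
\begin{equation}\label{Xlarge}
\P\bigl(X(\ls)\ge c_1T/2\bigr)\to1 .
\end{equation}

\emph{Step 2: $X$ is small near $P$.}
Let $\eta\in(0,1)$ and $\theta:=\eta^{k+2}$. The constants in this step do not depend on $\eta$. In the chart at $z_j$, put
\[
\tilde f_L(y):=\rho^{-2}(f_L(\rho y)-1),\qquad a_j(L):=\|\tilde f_L-\tilde f_P\|_{L^2(4B)} .
\]
In these coordinates the Voronoi cell $E_j$ of $z_j$ lies in $2B$, and the design has density at most $C\rho^k$. On $4B$, the function $\tilde f_P$ is the maximum of at most $C$ affine functions whose coefficients are bounded by $C$. Define
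\[
Z_j:=\sup\Bigl\{\sum_{i:\,u_i\in E_j}\xi_i(h_L-h_P)(u_i):\ a_j(L)\le\theta\Bigr\}\ge0 .
\]

Suppose that $a_j(L)\le\theta$. The convex function $\tilde f_L$ is then bounded in $L^2(4B)$, so it is bounded by $C$ and $C$-Lipschitz on $3B$. It follows that $|\tilde f_L-\tilde f_P|\le C\theta^{2/(k+2)}=C\eta^2$ on $3B$. Consider the slabs of half-width $\eta$ about the hyperplanes on which two of the affine pieces of $\tilde f_P$ agree. There are at most $C$ slabs, and the rest of $2B$ consists of at most $C$ convex regions.

On the $\eta$-neighborhood of one such region, $\tilde f_L-\tilde f_P$ is convex and bounded by $C\eta^2$. On the region itself it is therefore $C\eta$-Lipschitz. After extension to $[-2,2]^k$ and rescaling, it belongs to $C\eta\Lc$. The region contributes at most $C\eta\rho^2w(C\rho^k)$ to $\E Z_j$.

A slab meets $2B$ inside a box of volume $C\eta$. Extend $\tilde f_L$ from $2B$ to a $C$-Lipschitz convex function, and map the unit cube affinely onto the box. This gives a member of $C\Lc$. The terms involving the fixed function $\tilde f_P$ have mean zero. So the slab contributes at most $C\rho^2w(C\eta\rho^k)$ to $\E Z_j$.

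By \eqref{wfacts}, $\E Z_j\le C\sqrt\eta\,\rho^2w(\rho^k)$. The Efron--Stein inequality gives $\operatorname{Var}Z_j\le C\eta^4\rho^4N$. Together with \eqref{Tlow}, these bounds yield
\[
\E Z_j^2\le C\eta\,\rho^4w(\rho^k)^2 .
\]

The caps $\psi_{z_j}(4\rho B)$ have bounded overlap. Hence there is $c_3>0$ such that $\ell_r(L,P)\le c_3\theta\rho^2$ implies $\sum_ja_j(L)^2\le M\theta^2$. For any $L$, taking a convex combination of $L$ and $P$ shows that $E_j$ contributes at most $(1+a_j(L)/\theta)Z_j$ to $X(L)$. By the Cauchy--Schwarz inequality,
\[
\E\sup\{X(L):\ell_r(L,P)\le c_3\theta\rho^2\}\le2\Bigl(M\sum_j\E Z_j^2\Bigr)^{1/2}\le C\sqrt\eta\,T .
\]
This supremum is nonnegative. Fix $\eta$ so small that, by Markov's inequality, it is at least $c_1T/2$ with probability at most $1/4$. By \eqref{Xlarge}, for large $n$ we then have $\ell_r(\ls,P)>c_3\theta\rho^2$ with probability at least $1/2$. Therefore $R_{\mathrm{ls}}(n)\ge c\gamma_n$.
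\end{proof}

\appendix

\section{}\label{appA}

Here we prove the comparison results used in Sections \ref{wn} and \ref{rd}. Let $\theta$ be a random element of a finite set. For a map $a$ from this set to a Hilbert space, let $m_a$ and $I_a$ be the quantities in \eqref{immse} for the signal $a(\theta)$. Put $D_a(\theta,\theta'):=\|a(\theta)-a(\theta')\|^2$.

Aishwarya and Li \cite[Theorem 1.7]{AL} proved the following. If $T:\R^N\to\R^N$ is $1$-Lipschitz, $X$ is a random vector, $Z$ is an independent standard Gaussian vector and $s>0$, then the differential entropy of $T(X)+\sqrt sZ$ is at most that of $X+\sqrt sZ$. By Kirszbraun's extension theorem, it follows that $D_a\le D_b$ implies $I_a\le I_b$. Mutual information is subadditive over conditionally independent observations. Applying this to the direct sum of two maps gives
\begin{equation}\label{KP}
D_a\le D_b+D_c\quad\Longrightarrow\quad I_a\le I_b+I_c .
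\end{equation}

\begin{lemma}\label{compare}
Let $0<\delta\le1/4$, and suppose that $|D_a-D_b|\le\delta^2D_b+D_c$. Then
\[
m_a(t)\le(1+2\delta)\,m_b((1-2\delta)t)+\frac{4I_c(t)}{\delta t}.
\]
If $D_c$ is replaced in the hypothesis by a constant $\gamma$, the last term may be replaced by $\gamma/\delta$.
\end{lemma}

\begin{proof}
We have $D_a\le(1+\delta^2)D_b+D_c$ and $(1-\delta^2)D_b\le D_a+D_c$. By \eqref{KP},
\[
I_a(t)\le I_b((1+\delta^2)t)+I_c(t),\qquad I_a((1-\delta)t)\ge I_b((1-\delta-\delta^2)t)-I_c(t).
\]
Subtracting, and using \eqref{immse} on both sides, we get
\[
\frac{\delta t}2\,m_a(t)\le\frac{(\delta+2\delta^2)t}2\,m_b((1-2\delta)t)+2I_c(t).
\]
For the last assertion, take $c(\theta)=\sqrt{\gamma/2}\,e_\theta$ with orthonormal vectors $e_\theta$. Then $m_c\le\gamma/2$, so $I_c(t)\le t\gamma/4$.
\end{proof}

\begin{lemma}\label{stable}
Let $\F$ satisfy \eqref{bron}, and let $\Phi:\F\to\F'$. Let $\lambda$ be a measure of mass at most $\tau$ such that
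\[
\Bigl|\int(f-f')^2d\mu-\int(\Phi f-\Phi f')^2d\mu'\Bigr|\le\int(f-f')^2d\lambda\qquad\text{for all }f,f'\in\F .
\]
Then, for $0<\delta\le1/4$,
\[
\ur(\F,\mu)\le(1+8\delta)\,\ur(\F',\mu')+4(C_0+1)\tau^{1-\beta}/\delta .
\]
The same inequality holds with $\lr$ in place of $\ur$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{compare} to an arbitrary prior on $\F$, with $a(f)=f\in L^2(\mu)$, $b(f)=\Phi f\in L^2(\mu')$ and $c(f)=f\in L^2(\lambda)$. Bound $I_c$ by (P3), take the supremum over priors, and multiply by $t^\beta$. Finally, $(1+2\delta)(1-2\delta)^{-\beta}\le1+8\delta$.
\end{proof}

\section{}\label{appB}

The two lemmas in this appendix are of a standard kind, and they hold for every design measure $\nu$. The second is a version of the usual oracle inequality for selection by least squares; compare \cite{We}.

\begin{lemma}\label{design}
For $\Gamma>0$ and $0<\delta<1$ there is $\eta>0$ with the following property. For all large $n$, with probability at least $1-\exp(-n^{1-\beta})$, inequality \eqref{iso} holds for every pair in $\K^d(\Gamma)$ at Hausdorff distance at most $2\eta$.
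\end{lemma}

\begin{proof}
Put $s:=\delta^2n^{-\beta/2}/10$. Consider a fixed pair at Hausdorff distance at most $3\eta$. If $|\ell_f-\ell_r|>s$, then $|\ell_f^2-\ell_r^2|>s\max(s,\ell_r)$. By Bernstein's inequality, this has probability at most
\[
2\exp\bigl(-ns^2/(24\eta^2)\bigr)=2\exp\bigl(-c\,\delta^4n^{1-\beta}/\eta^2\bigr).
\]
By \eqref{bron}, $\K^d(\Gamma)$ has a Hausdorff $s$-net with at most $\exp(C_{\Gamma,\delta}\,n^{1-\beta})$ elements. For small $\eta$, a union bound shows that, with the required probability, $|\ell_f-\ell_r|\le s$ for all pairs in the net at distance at most $3\eta$.

Once $2s\le\eta$, the triangle inequality gives $|\ell_f-\ell_r|\le5s$ for every pair at distance at most $2\eta$. Hence $|\ell_f^2-\ell_r^2|\le10s\min(\ell_f,\ell_r)+25s^2$, which implies \eqref{iso}.
\end{proof}

\begin{lemma}\label{select}
Let $h_K,g_1,\dots,g_J$ be bounded in absolute value by $H$ on the sphere. Let $\hat\jmath$ minimize $\sum_i(Y_i-g_j(u_i))^2$, and put $\varrho_j:=\int(g_j-h_K)^2d\nu$. Then, for $0<\delta<1$,
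\[
(1-\delta)\,\E_K\varrho_{\hat\jmath}\le\min_j\varrho_j+\frac{2(\sigma^2+H^2)\log J}{\delta n}.
\]
\end{lemma}

\begin{proof}
Let $D_j:=(g_j-h_K)(u)$ and $Z_j:=D_j^2-2\xi D_j$ for a single observation $(u,\xi)$. Let $\bar Z_j$ be the sample mean of $Z_j$. Then $\E\bar Z_j=\varrho_j$, and $\hat\jmath$ minimizes $\bar Z_j$.

Put $\lambda:=\delta/(2\sigma^2+2H^2)$. Since $D_j^2\le4H^2$ and $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
\[
\E e^{-\lambda Z_j}=\E e^{-(\lambda-2\lambda^2\sigma^2)D_j^2}\le e^{-\lambda(1-\delta)\varrho_j}.
\]
By Jensen's inequality, $\E\max_j((1-\delta)\varrho_j-\bar Z_j)\le\log J/(n\lambda)$. It remains to note that $\E\bar Z_{\hat\jmath}\le\min_j\varrho_j$.
\end{proof}

\section{}\label{appC}

We prove the estimates used for Theorem \ref{high}. Constants here may depend on $d$ and $\sigma$.

\begin{lemma}\label{width}
The inequalities \eqref{wfacts} hold for $k\ge4$. The first of them holds without the condition $ns\ge2$.
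\end{lemma}

\begin{proof}
Recall that $\D([0,1]^k)\subset C\Lc$ after restriction to the cube. Extend $f\in\Lc$ to a convex $1$-Lipschitz function on $\R^k$, and put $v_f:=(f+k-q)_+$. Then $q+v_f$ is convex, $v_f=f+k-q$ on $[0,1]^k$, and $v_f$ vanishes outside $RB$, where $R=k+2$.

For $a\le1/(3R)$, choose at least $ca^{-k}$ disjoint balls $z_j+RaB$ in the unit cube. For any $f_j\in\Lc$,
\[
q+\sum_ja^2v_{f_j}\bigl((\cdot-z_j)/a\bigr)\in\D([0,1]^k).
\]
Choose $f_j$ to maximize the noise sum over the points in $z_j+[0,a]^k$. The remaining terms have mean zero, so $w(s)\ge ca^{2-k}w(a^ks)$. Together with the monotonicity of $w$, this gives
\[
w(\eta s)\le C\eta^{1-2/k}w(s)\qquad\text{for }0<\eta\le1 .
\]
The first inequality of \eqref{wfacts} follows because $k\ge4$. The constant functions $\pm1$ show that $w(1/n)\ge c$. Taking $\eta=1/N$ then gives the second inequality.

Now let $k=4$ and $J:=1+\lfloor\log_{16}N\rfloor$. Fix a nonzero smooth function $\varphi$ with compact support in $(0,1)^4$. For a dyadic cube $Q$ of level $j\in\{0,\dots,J-1\}$, with side $2^{-j}$ and corner $x_Q$, put
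\[
\varphi_Q(x):=4^{-j}\varphi(2^j(x-x_Q)),\qquad S_Q:=\sum_i\xi_i\varphi_Q(X_i),\qquad\epsilon_Q:=\operatorname{sign}S_Q .
\]
We have $\E S_Q^2=CN16^{-2j}$. Since $N16^{-j}\ge1$, we also have $\E S_Q^4\le C(\E S_Q^2)^2$. Hence $\E|S_Q|\ge c\sqrt N\,16^{-j}$, and the sum of $\E|S_Q|$ over the cubes of any one level is at least $c\sqrt N$.

Let $H_j$ be the sum of $\epsilon_Q\nabla^2\varphi_Q$ over the cubes of level less than $j$. The increment $H_{j+1}-H_j$ is bounded by $C$, is $C2^j$-Lipschitz, and has mean zero on every cube of level $j$. Thus $H_j$ oscillates by at most $C$ on such a cube, and has the same average there as $H_J$. It follows that $\int|H_{j+1}|^2\le\int|H_j|^2+C$. So $\int|H_J|^2\le CJ$, whatever the signs.

Let $\lambda\ge1$. Discard a cube if the average of $H_J$ over it, or over one of its ancestors, has norm greater than $\lambda\sqrt J$. By Doob's maximal inequality, at most a fraction $C/\lambda^2$ of the cubes of each level is discarded. By the Cauchy--Schwarz inequality, the expected sum of $|S_Q|$ over the discarded cubes of one level is at most $C\sqrt N/\lambda$. Fix $\lambda$ so large that
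\[
\E\sum_{Q\text{ retained}}|S_Q|\ge cJ\sqrt N .
\]
The retained cubes that contain a given point are those of levels $0,\dots,j$, for some $j$. At that point the Hessian of $\sum_{Q\text{ retained}}\epsilon_Q\varphi_Q$ equals $H_{j+1}$, whose norm is at most $\lambda\sqrt J+C$. Therefore
\[
q+\frac1{\lambda\sqrt J+C}\sum_{Q\text{ retained}}\epsilon_Q\varphi_Q\in\D([0,1]^4).
\]
The expected noise sum of this function is at least $c\sqrt{JN}$, which proves the third inequality.
\end{proof}

\end{document}
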